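\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[authoryear]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\dft}{\operatorname{def}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}

\begin{document}

\title{Products of Free Unitary Operators Generate\\ Free Group Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}\textbf{Abstract}\end{center}
\begin{quotation}
We show that the product of sufficiently many free copies of any tuple of unitary operators generates the reduced $C^*$-algebra of a free group. We find the exact exponential rate of approach to free Haar generators, a necessary and sufficient condition for factors that are not identically distributed, and a free Kawada--It\^o theorem for unitary matrices. These results follow from a rigidity theorem for free Markov triples, which also shows that the liberation process produces the free product of two finite-dimensional algebras in finite time.
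\end{quotation}

\section{Introduction}

Consider $d$ unitary operators in a von Neumann algebra with a faithful normal tracial state $\tau$. If $d=1$, their distribution is a probability measure on the unit circle. If $d>1$, the distribution is the list of the traces of all words in the operators and their adjoints, and it determines the $C^*$-algebra that they generate. The role of the uniform law is played by \emph{free Haar unitaries}, for which every nontrivial reduced word has trace zero. They generate the reduced $C^*$-algebra $C_r^*(\mathbb F_d)$ and the von Neumann algebra $L(\mathbb F_d)$ of the free group.

\citet{kargin} determined when a product of free unitary operators converges to the uniform law. Suppose that we multiply free $d$-tuples, coordinate by coordinate. When do the products approach free Haar unitaries, and how fast? What algebra do they generate after finitely many steps?

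Let $X_k=(X_{k,1},\dots,X_{k,d})$, $k\ge1$, be tuples of unitaries. Different tuples are free, but nothing is assumed about the relations inside a tuple. Put $X_{k,0}=1$ and $\Pi_{m,n}=X_m\cdots X_n$. The norm of a tuple is the largest norm of its coordinates.

\begin{theorem}\label{tuples}
The following conditions are equivalent:\newline
(i) For every $m$ and all $0\le i<j\le d$, $\prod_{k=m}^n\tau(X_{k,i}X_{k,j}^*)\to0$ as $n\to\infty$.\newline
(ii) For every $m$, $\Pi_{m,n}$ converges in distribution to $d$ free Haar unitaries.\newline
(iii) For every $m$ and all large $n$, there is a $d$-tuple $U_{m,n}$ of free Haar unitaries such that
\[
C^*(U_{m,n})=C^*(\Pi_{m,n}),\qquad\text{and}\qquad\|\Pi_{m,n}-U_{m,n}\|\to0\text{ as }n\to\infty .
\]
Suppose that the tuples are identically distributed, and let $\rho=\max_{i<j}|\tau(X_{1,i}X_{1,j}^*)|$. There is an absolute constant $c$ such that $U_{1,n}$ exists as soon as $n\ge4$ and $\rho^{n-3}\le(d+1)^{-c}$, and it satisfies
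\[
\tfrac12\rho^n\le\|\Pi_{1,n}-U_{1,n}\|\le(d+1)^c\rho^{n-3}.
\]
\end{theorem}

Thus, up to a small change of generators, the limit is reached in finitely many steps. If $\rho=1$, then two of the operators $1,X_{1,1},\dots,X_{1,d}$ are proportional and one coordinate can be discarded. So \emph{every} tuple eventually produces the algebra of a free group.

Several consequences of (iii) are immediate. The norm of every $*$-polynomial in $\Pi_{1,n}$ converges to its norm in $C^*_r(\mathbb F_d)$. For large $n$, every self-adjoint polynomial in $\Pi_{1,n}$ has connected spectrum, because $C_r^*(\mathbb F_d)$ has no nontrivial projections \citep{pv}. The product generates $L(\mathbb F_d)$, so its distribution can be approximated by matrices, although this may be impossible for the factors \citep{mip}.

Tuples are diagonal matrices, so Theorem \ref{tuples} corresponds to random walks on a torus. The next theorem corresponds to random walks on an arbitrary compact matrix group. Call $G\subset U(d)$ a \emph{block group} if, in some orthonormal basis, it consists of all matrices
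\begin{equation}\label{block}
1_{m_0}\oplus g_1^{\oplus m_1}\oplus\dots\oplus g_s^{\oplus m_s},\qquad g_j\in U(d_j).
\end{equation}
Such a group has a canonical \emph{free Haar element}, whose definition is recalled in Section \ref{background}.

\begin{theorem}\label{matrices}
Let $X_1,X_2,\dots$ be unitary $d$-by-$d$ matrices with operator entries, whose families of entries are free and identically distributed. Let $\Pi_n=X_1\cdots X_n$. There exist a block group $G$, a matrix $V\in U(d)$ normalizing $G$, and $\rho<1$ with the following property. For all large $n$ there is a free Haar element $U_n$ of $G$ such that
\[
\|\Pi_n-U_nV^n\|\le\rho^n,
\]
and the entries of $U_n$ and of $\Pi_n$ generate the same $C^*$-algebra. In particular, the entries of $\Pi_n$ generate the von Neumann algebra $L(\mathbb F_r)$ with $r=\dim G$.
\end{theorem}

Both theorems come from a statement about three subalgebras. Let $B_1,B,B_2$ be finite-dimensional algebras with a common subalgebra $D$. Following \citet{voi99}, we call $(B_1,B,B_2)$ a \emph{free Markov triple} if $B_1\vee B$ and $B\vee B_2$ are free over $B$. For $Q\supset D$, let $Q^\circ$ be the orthogonal complement of $D$ in $Q$. Define the \emph{defect} of two such algebras by
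\[
\dft(Q,Q')=\sup\max\{|\tau(ab)|,\ |\tau(aba'b')|\},
\]
where $a,a'\in Q^\circ$ and $b,b'\in Q'^\circ$ have norm at most $1$. We say that a unitary $W$ \emph{frees $Q$ from $Q'$} if it belongs to $C^*(Q,Q')$, commutes with $D$, and the algebras $WQW^*$ and $Q'$ are free over $D$ and generate $C^*(Q,Q')$. Finally, $Q$ has \emph{size at most} $\kappa$ if each of its nonzero projections has trace at least $1/\kappa$. We always take $\kappa\ge2$.

\begin{theorem}\label{markov}
There is an absolute constant $c$ with the following property. Let $(B_1,B,B_2)$ be a free Markov triple of algebras of size at most $\kappa$ that contain $D$. If
\[
\dft(B_1,B)\le\eps,\qquad\dft(B_2,B)\le\eps,\qquad\eps\le\kappa^{-c},
\]
then some unitary $W$ with $\|W-1\|\le\kappa^c\eps^2$ frees $B_1$ from $B_2$. In particular, $C^*(B_1,B_2)$ is isomorphic to the reduced amalgamated free product $B_1*_DB_2$ by a trace-preserving isomorphism.
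\end{theorem}

The hypothesis involves only moments of order two and four, while the conclusion identifies the whole algebra. It applies to Voiculescu's liberation process.

\begin{corollary}\label{liberation}
Let $Q_1,Q_2$ be algebras of size at most $\kappa$ in arbitrary relative position, and let $u_t$ be a free unitary Brownian motion, free from $Q_1\vee Q_2$. If $t\ge c\log\kappa$, then $u_tQ_1u_t^*$ is freed from $Q_2$, with $D=\mathbb C$, by a unitary $W$ such that $\|W-1\|\le\kappa^ce^{-t}$. Here $c$ is an absolute constant.
\end{corollary}

The classical model for Theorem \ref{matrices} is the theorem of \citet{ki}, by which a random walk on a compact group equidistributes on cosets of a closed subgroup. That free convolutions converge in an unusually strong sense was discovered by \citet{bv}. For identically distributed factors on the circle, \citet{awz} proved uniform convergence of the densities to the Haar density. These results rest on analytic functions of one variable and concern one operator. For unitary matrices with operator entries, \citet{mcc} constructed the free Haar element, and \citet{cu} showed that its distribution absorbs every trace under free convolution. Regularity of the liberation process for two projections was studied by \citet{ck} and \citet{iu}.

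The closest isomorphism theorems come from free transport, introduced by \citet{gs} and developed by \citet{dgs} and \citet{jekel}. They start from a free Gibbs law with a regular potential, and no such potential is given in our problem. The recent isomorphism theorems of \citet{shl} and \citet{eln} concern algebras that are presented as free products, and we do not use them. We borrow two ideas. One is transport by a flow, which goes back to \citet{moser} and is used in free probability by \citet{dgs}. The other is the liberation derivation of \citet{voi99}, with the identity that expresses freeness in terms of it. The new ingredient is a closed system of equations for the conditional expectation onto $B_1\vee B_2$, which can be solved in convergent power series.

As an example, let $X_k$ be a random vector of $d$ signs, in which no sign and no product of two different signs is constant. Independent products of these vectors never leave the finite group $\{\pm1\}^d$. Free products generate $C_r^*(\mathbb F_d)$ after $O(1+\log(d+1)/\log(1/\rho))$ steps.

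Section \ref{background} collects definitions, and Section \ref{outline} describes the plan of the proof. Section \ref{auxiliary} contains auxiliary lemmas. Section \ref{analysis} derives all the results from one key proposition, which is proved in Section \ref{keyproof}. Section \ref{conclusion} is a summary.

\section{Definitions and Background}\label{background}

We work in a von Neumann algebra $M$ with a faithful normal tracial state $\tau$, and write $\|a\|_2=\tau(a^*a)^{1/2}$. Subalgebras are unital von Neumann subalgebras unless they are denoted by $C^*(\cdot)$. The subalgebra generated by $Q$ and $Q'$ is $Q\vee Q'$, and $E_Q$ is the trace-preserving conditional expectation onto $Q$. We put $a^\circ=a-E_Da$. Since $\tau$ is faithful, tuples with the same distribution generate isomorphic $C^*$-algebras.

\begin{definition}
Subalgebras $A_k\supset B$ are \emph{free over} $B$ if $E_B(a_1\cdots a_l)=0$ whenever $a_s\in A_{k(s)}$, $E_Ba_s=0$, and $k(s)\ne k(s+1)$.
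\end{definition}

We use the following standard facts; see \citet{vdn}. Tracial algebras with a common subalgebra $B$ have a tracial free product over $B$. The joint distribution of algebras that are free over $B$ is determined by their individual distributions, and freeness is preserved by grouping. If the $A_k$ are free, then the $M_N\otimes A_k$ are free over $M_N$. If $A_1,A_2$ are free over $B$, then $L^2(A_1\vee A_2)$ is the orthogonal sum of $L^2(B)$ and the spaces spanned by the alternating $B$-centered words of each pattern. In particular, $E_{A_1}=E_B$ on $A_2$.

\begin{definition}
Let $u$ be a Haar unitary free from $M_d$. The \emph{free Haar element of} $U(d)$ is the matrix $Y$ with entries $Y_{ab}=e_{1a}ue_{b1}$ in the corner $e_{11}(M_d\vee u)e_{11}$, with normalized trace. The \emph{free Haar element of a block group} is obtained by substituting such matrices, with free families of entries, for $g_1,\dots,g_s$ in \eqref{block}. We give the same name to any matrix whose entries have the same distribution.
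\end{definition}

For $U(d)$, freeness gives $\tau(Y_{ab})=0$ and $\tau(Y_{ab}Y_{a'b'}^*)=\delta_{aa'}\delta_{bb'}/d$, as for the classical Haar measure. We cite two results about $Y$. The product of two free copies of $Y$ is distributed as $Y$ \citep{cu}, and the entries of $Y$ generate $L(\mathbb F_{d^2})$ \citep{dyk}. Hence the first statement holds for every block group $G$, and the entries of its free Haar element generate $L(\mathbb F_{\dim G})$.

About free unitary Brownian motion we need only that $\tau(u_t)=e^{-t/2}$, that $u_t$ and $u_t^*$ have the same distribution, and that $u_t$ is a product of two free copies of $u_{t/2}$ \citep{biane}.

Let $\cP_r$ be the Banach $*$-algebra of series $P=\sum_wp_ww$ in noncommuting self-adjoint letters $z_1,\dots,z_m$, with the norm
\[
|P|_r=\sum_w|p_w|\,r^{|w|},
\]
where $|w|$ is the length of the word $w$. If $y$ is a tuple in a unital Banach algebra and $\|y\|\le r$, then $\|P(y)\|\le|P|_r$. On the ball $\|y\|\le r-1$, the map $y\mapsto P(y)$ can be differentiated term by term and has Lipschitz constant at most $|P|_r$, because $l(r-1)^{l-1}\le r^l$.

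From now on, $C$ denotes a quantity bounded by an absolute power of $\kappa$, which may change from line to line. A number is \emph{small} if it is at most $1/C$ for a suitable such $C$.

\section{Outline of the Proof}\label{outline}

To prove Theorem \ref{markov}, we adjoin a free symmetry $H$ and conjugate $B_1$ by $\exp(\mathrm i\pi tH/2)$. At $t=1$ the rotated algebra is exactly free from $B_2$. The rotation takes place in a larger algebra, but its effect on the distribution at time $t$ depends only on the conditional expectation of $H$ onto the algebra generated by $B_2$ and the rotated $B_1$. Suppose that this expectation is a small power series in the generators. Then an ordinary differential equation reproduces the rotation by an invertible change of generators inside $C^*(B_1,B_2)$.

The main task is to produce this power series. The Markov property gives quadratic equations for the conditional expectation. We first solve these equations in a space of power series by the contraction principle. We then use a second contraction estimate, in the dual space, to show that the solution is the true conditional expectation.

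Products enter as follows. If unitaries $Y$ and $Z$ are free over $B$, then $(ZBZ^*,B,Y^*BY)$ is a free Markov triple, and its outer pair is conjugate to $(YZB(YZ)^*,B)$. When $B$ is a matrix algebra, this pair encodes the entries of $YZ$.

\section{Auxiliary Lemmas}\label{auxiliary}

\begin{lemma}\label{basis}
Let $Q\supset D$ have size at most $\kappa$. Then $\dim Q\le\kappa^2$, $\|b\|^2\le\kappa\|b\|_2^2$ for $b\in Q$, and
\begin{equation}\label{test}
\|E_Qv\|\le\kappa\sup\{|\tau(vb)|:b\in Q,\ \|b\|\le1\},\qquad v\in M.
\end{equation}
There is a family of at most $\kappa^2$ elements $e\in Q^\circ$, of norm at most $\sqrt\kappa$, such that
\begin{equation}\label{pp}
E_Qv-E_Dv=\sum_eeE_D(e^*v)=\sum_eE_D(ve)e^*,\qquad v\in M.
\end{equation}
\end{lemma}

\textbf{Proof:} The sizes of the matrix blocks of $Q$ add up to at most $\kappa$, and the top spectral projection of $b^*b$ has trace at least $1/\kappa$. This proves the first two claims. The second claim, applied to $E_Qv$, gives \eqref{test}. Apply the Gram--Schmidt process to the right $D$-module $Q^\circ$ with the inner product $E_D(a^*b)$, taking inverses on supports. We obtain an orthogonal generating family for which each $E_D(e^*e)$ is a projection. It satisfies $\|e\|_2\le1$ and the first equality in \eqref{pp}. The second equality follows by taking adjoints. QED.

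We call this family a \emph{module basis} of $Q^\circ$; compare \citet{pp}.

\begin{lemma}\label{defect}
Let $Q,Q'$ have size at most $\kappa$, and let $\dft(Q,Q')\le\eps$. For contractions $a\in Q^\circ$ and $b,b'\in Q'^\circ$,
\[
\|E_Qb\|\le C\eps,\qquad\|E_Q(bab')\|\le C\eps .
\]
Moreover, $\|E_Dy\|\le C\eps$ for every alternating product $y$ of one to four contractions from $Q^\circ$ and $Q'^\circ$.
\end{lemma}

\textbf{Proof:} By \eqref{test}, it is enough to pair $b$ and $bab'$ with elements of $Q^\circ$ and of $D$. The first pairings are bounded by the definition of the defect. For $\zeta\in D$ we have $\tau(\zeta b)=0$ and $\tau(\zeta bab')=\tau(a(b'\zeta b)^\circ)$. The last claim follows from $E_D=E_DE_Q$, the module property of $E_Q$, and the symmetry between $Q$ and $Q'$. QED.

\begin{lemma}\label{words}
Let $(B_1,B,B_2)$ be a free Markov triple of algebras containing $D$. Suppose that $\|E_Ba\|\le\eta\|a\|$ for $a\in B_1^\circ\cup B_2^\circ$, where $\eta\le1$. Then\newline
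(i) $\dft(B_1,B_2)\le C\eta^2$;\newline
(ii) $|\tau(Tb_1\cdots b_l)|\le6^l\eta\|T\|$ for $T\in B^\circ$ and contractions $b_s\in B_1\cup B_2$.
\end{lemma}

\textbf{Proof:} (i) In an alternating word of length two or four, write each letter as $(a-E_Ba)+E_Ba$ and expand. The term with no factor $E_Ba$ has trace zero by freeness. So does a term with exactly one such factor: rotate this factor to the front and absorb it in the next letter. The other terms are at most $C\eta^2$.

(ii) The product $b_1\cdots b_l$ is a sum of elements of $D$ and of alternating words $a_1\cdots a_k$, $k\le l$, with letters in $B_1^\circ$ and $B_2^\circ$. Give each term the product of the norms of its letters as a weight. The total weight can be kept at most $3^l$. Indeed, when a term is multiplied on the left by $b_s$, we merge $b_s$ with the first letter if they lie in the same algebra, and split the new first letter $a$ as $a^\circ+E_Da$. This at most triples the weight.

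By freeness, $E_B$ vanishes on the product of the elements $a_s-E_Ba_s$. Therefore
\[
\|E_B(a_1\cdots a_k)\|\le((1+\eta)^k-1)\prod\|a_s\|\le2^l\eta\prod\|a_s\|.
\]
Since $T$ belongs to $B$ and is orthogonal to $D$, the claim follows. QED.

\begin{lemma}\label{adjoin}
Let $A_1,A_2$ be free over $B\supset D$, and let $Q\supset D$ be free from $A_1\vee A_2$ over $D$. Then $A_1\vee Q$ and $A_2$ are free over $B$.
\end{lemma}

\textbf{Proof:} The $B$-centered part of the algebra generated by $A_1$ and $Q$ is spanned by the $B$-centered part of $A_1$ and the words $a_0q_1a_1\cdots q_ka_k$, where $k\ge1$, $q_s\in Q^\circ$, $a_s\in A_1$, and the interior $a_s$ lie in $A_1^\circ$. Multiply such elements alternately with $B$-centered elements of $A_2$. If no $q$ occurs, then $E_B$ of the product is zero by assumption. Otherwise, every stretch between consecutive $q$'s is $D$-centered, by the freeness of $A_1$ and $A_2$. So the product is orthogonal to $A_1\vee A_2$. QED.

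The last lemma is the form of Moser's argument that we need.

\begin{lemma}\label{flow}
Let $x(t)$, $0\le t\le1$, be a path of tuples of self-adjoint contractions that is continuously differentiable in norm. Let $h_t$ be a continuous path of tuples of self-adjoint elements of $\cP_{12}$, with $|h_t|_{12}\le\eta\le1$. Suppose that each coordinate of $x'(t)-h_t(x(t))$ is orthogonal to $C^*(x(t))$. Then there is a tuple $y$ with the distribution of $x(1)$ such that
\[
C^*(y)=C^*(x(0)),\qquad\|y-x(0)\|\le\eta .
\]
If the $a$-th coordinate of $h_t$ vanishes for all $t$, then $y_a=x_a(0)$.
\end{lemma}

\textbf{Proof:} In the space of tuples of self-adjoint elements of $\cP_4$, solve
\[
\partial_tF_{s,t}=h_t(F_{s,t}),\qquad F_{s,s}=z.
\]
On the ball of radius $11$ the vector field is Lipschitz and bounded by $\eta$. So the solution exists for all $s,t\in[0,1]$, and $|F_{s,t}-z|_4\le\eta$. In particular $|F_{s,t}|_3\le4$, and substitution of $F_{s,t}$ is a contractive homomorphism from $\cP_4$ to $\cP_3$. Uniqueness of solutions in $\cP_3$ gives $F_{t,u}(F_{s,t})=F_{s,u}$. Put $y=F_{0,1}(x(0))$. Then $x(0)=F_{1,0}(y)$, and it remains only to find the distribution of $y$.

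Fix a polynomial $P$, and let $P_t=P(F_{t,1})\in\cP_4$ and $\varphi(t)=\tau(P_t(x(t)))$. For fixed $t$ we have $\varphi(s)=\tau(P_t(y_s))$, where $y_s=F_{s,t}(x(s))$. Since $F_{s,t}=z+(t-s)h_t+o(t-s)$ in $\cP_4$, the derivative of $y_s$ at $s=t$ is $x'(t)-h_t(x(t))$. By termwise differentiation and the trace property, $\varphi'(t)$ is a sum of pairings of the coordinates of this derivative with elements of $C^*(x(t))$. Hence $\varphi'=0$, and $\tau(P(y))=\varphi(0)=\varphi(1)=\tau(P(x(1)))$. QED.

\section{Analysis}\label{analysis}

Let $B_1,B,B_2\supset D$ have size at most $\kappa$. Choose self-adjoint orthonormal bases of $B_1$ and $B_2$, divide them by $\sqrt\kappa$, and list them together as a tuple $x=(x_1,\dots,x_m)$ of contractions. The letter $z_a$ has \emph{type} $j$ if $x_a$ comes from the basis of $B_j$. Let $\cT$ be a module basis of $B^\circ$. Let $\cF_j$ consist of $1$ and a module basis of $B_j^\circ$.

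\begin{proposition}\label{key}
Let $A_1\supset B_1\vee B$ and $A_2\supset B_2\vee B$ be free over $B$. Suppose that $\dft(B_j,B)\le\eps$ for $j=1,2$, where $\eps$ is small. Then there are bounded linear maps $\Theta_j:A_j\to\cP_{12}$ such that, for $v\in A_j$, the operator $v-E_{B_j}v-\Theta_j(v)(x)$ is orthogonal to $C^*(x)$, and
\begin{equation}\label{keybound}
|\Theta_j(v)|_{12}\le C\eps\Big(\eps\|v\|+\max_{f\in\cF_j,\,T\in\cT}\|E_{B_j}(T^*f^*v)\|\Big).
\end{equation}
Suppose that $B_1$ and its bases are conjugated by a norm-continuous path of unitaries in $A_1$ that commute with $D$, and that the hypothesis holds along the path. Then the maps $\Theta_j$ vary continuously in norm.
\end{proposition}

The proof is deferred to Section \ref{keyproof}.

\medskip
\textbf{Proof of Theorem \ref{markov}:} Pass to the free product of $M$ and $D\otimes\mathbb C^2$ over $D$, where $\mathbb C^2$ carries the uniform trace, and let $H=1\otimes(1,-1)$. By Lemma \ref{adjoin}, $A_1=B_1\vee B\vee H$ and $A_2=B_2\vee B$ are free over $B$. Put
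\[
\omega_t=\cos(\pi t/2)+\mathrm iH\sin(\pi t/2),\qquad B_1(t)=\omega_tB_1\omega_t^*.
\]
Conjugate $\cF_1$ and the coordinates of type 1 by $\omega_t$, and call the resulting tuple $x(t)$. The algebra $B_1(1)=HB_1H$ is free from $B_2$ over $D$, because $E_DH=0$.

First we check that $\dft(B_1(t),B)\le C\eps$. Take contractions $a,a'\in B_1^\circ$ and $b,b'\in B^\circ$, and expand each $\omega_t$ in $\tau(\omega_ta\omega_t^*b)$ and $\tau(\omega_ta\omega_t^*b\,\omega_ta'\omega_t^*b')$. The term without $H$ is at most $\eps$. Each other term is a bounded multiple of $\tau(Hy_1\cdots Hy_k)$, where the $y_s$ are alternating words of length one to four. By Lemma \ref{defect}, replacing each $y_s$ by $y_s^\circ$ changes this trace by at most $C\eps$, and after the replacement it is zero. So Proposition \ref{key} applies along the path, with $C\eps$ in place of $\eps$.

Next we estimate the right-hand side of \eqref{keybound} for $v=H$. We have $E_{B_1(t)}H=0$, since $H$ commutes with $\omega_t$ and is orthogonal to $B_1$. Write $f^*=\omega_ta\omega_t^*$ with $a\in B_1$. The pairing of $T^*f^*H$ with $\omega_ta'\omega_t^*$, where $a'\in B_1$ is a contraction, equals $\tau(a'\omega_t^*T^*\omega_taH)$. The terms that are odd in $H$ vanish, because $H\mapsto-H$ defines a trace-preserving automorphism that fixes $M$. The other two terms are bounded multiples of
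\begin{align*}
\tau(a'HT^*aH)&=\tau(E_D(a')E_D(T^*a)),\\
\tau(a'T^*HaH)&=\tau(E_D(a'T^*)E_D(a)).
\end{align*}
Both are at most $C\eps$ in absolute value, since $\|E_{B_1}T^*\|\le C\eps$. By \eqref{test} and Proposition \ref{key}, there is a continuous path $\Xi_t\in\cP_{12}$ such that $|\Xi_t|_{12}\le C\eps^2$ and $H-\Xi_t(x(t))$ is orthogonal to $C^*(x(t))$. Replacing $\Xi_t$ by its real part, we may assume that it is self-adjoint.

Put $h_{t,a}=(\mathrm i\pi/2)[\Xi_t,z_a]$ for letters of type 1, and $h_{t,a}=0$ for letters of type 2. For type 1 we have $x_a'(t)=(\mathrm i\pi/2)[H,x_a(t)]$, so the trace property shows that Lemma \ref{flow} applies with $\eta=C\eps^2$. It gives a trace-preserving isomorphism
\[
\alpha:C^*(HB_1H,B_2)\to C^*(B_1,B_2)
\]
that is the identity on $B_2$. The homomorphism $\phi(b)=\alpha(HbH)$ of $B_1$ satisfies $\|\phi(b)-b\|\le C\eps^2\|b\|$. It fixes $D$, because $D\subset B_2$ commutes with $H$.

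Let $J=\int\phi(g)g^*\,dg$, where $dg$ is the Haar measure of the unitary group of $B_1$. Then $\phi(b)J=Jb$ and $\|J-1\|\le C\eps^2$. The unitary $W=J(J^*J)^{-1/2}$ lies in $C^*(B_1,B_2)$ and satisfies $WbW^*=\phi(b)$ and $\|W-1\|\le C\eps^2$. Thus it frees $B_1$ from $B_2$. QED.

\medskip
We turn to products. For a unitary $X$ with $XDX^*=D$, define $\Phi_X(b)=E_B(XbX^*)$ on $B$. Let $\rho(X)$ be the norm of $\Phi_X$ on $(B^\circ,\|\cdot\|_2)$. The adjoint of $\Phi_X$ is $\Phi_{X^*}$, so $\rho(X^*)=\rho(X)$. If $B\vee X$ and $B\vee Y$ are free over $B$, then $\Phi_{XY}=\Phi_X\Phi_Y$, because $E_{B\vee X}=E_B$ on $B\vee Y$.

\begin{proposition}\label{four}
Let $B\supset D$ have size at most $\kappa$. Let $X_1,\dots,X_4$ be unitaries that normalize $D$, such that the algebras $B\vee X_k$ are free over $B$. Put $\Pi=X_1X_2X_3X_4$. If $\rho=\max\rho(X_k)$ is small, then some unitary $W$ with $\|W-1\|\le C\rho^4$ frees $\Pi B\Pi^*$ from $B$.
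\end{proposition}

\textbf{Proof:} Put $Y=X_1X_2$ and $Z=X_3X_4$. Lemma \ref{words}(i) applies to $(X_4BX_4^*,B,X_3^*BX_3)$ with $\eta=\sqrt\kappa\,\rho$. After conjugation by $X_3$ it gives $\dft(ZBZ^*,B)\le C\rho^2$. In the same way, $\dft(Y^*BY,B)\le C\rho^2$. Apply Theorem \ref{markov} to $(ZBZ^*,B,Y^*BY)$, and conjugate the result by $Y$. QED.

\medskip
Now take $B=M_{d+1}\otimes1\subset M_{d+1}\otimes M$, with indices $0,\dots,d$, so that $\kappa=d+1$. For a $d$-by-$d$ matrix $X$ write $\widehat X=1\oplus X$. Let $D\subset B$ be a subalgebra that contains $e_{00}$. Its commutant in $B$ is a direct sum of matrix algebras, and the summand that acts on the zeroth basis vector is one-dimensional. Therefore
\[
G=\{g\in U(d):\widehat g\text{ commutes with }D\}
\]
is a block group, and the matrices $\widehat g$, $g\in G$, span this commutant.

\begin{lemma}\label{entries}
Let $\Pi\in M_d\otimes M$ be a unitary such that $\widehat\Pi$ commutes with $D$. Suppose that $W$ frees $\widehat\Pi B\widehat\Pi^*$ from $B$. Then there is a free Haar element $U$ of $G$ such that $\|U-\Pi\|\le2\|W-1\|$, and the entries of $U$ and of $\Pi$ generate the same $C^*$-algebra.
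\end{lemma}

\textbf{Proof:} For every unitary $U\in M_d\otimes M$ and every $b\ge1$,
\begin{equation}\label{recover}
\widehat Ue_{b0}\widehat U^*=\sum_{a\ge1}e_{a0}\otimes U_{ab}.
\end{equation}
Hence $C^*(B,\widehat UB\widehat U^*)=M_{d+1}\otimes C^*(\{U_{ab}\})$. Since $W$ commutes with $e_{00}$, its entry $W_{00}$ is unitary. Define $U$ by $\widehat U=W\widehat\Pi(1\otimes W_{00}^*)$. Then $\widehat UB\widehat U^*=W\widehat\Pi B\widehat\Pi^*W^*$, and the claims about the norm and the $C^*$-algebra follow.

The unitary $\widehat U$ commutes with $D$, and $\widehat UB\widehat U^*$ is free from $B$ over $D$. By \eqref{recover}, these two properties determine the distribution of its entries. It remains to check them for a free Haar element $Y$ of $G$. The first is clear. The first and second moments of $Y$ give
\[
\Phi_{\widehat Y}(b)=\int_G\widehat g\,b\,\widehat g^{\,*}\,dg=E_Db .
\]
Let $Z$ be a free copy of $Y$. The $D$-centered elements of $\widehat Y^*B\widehat Y$ and $\widehat ZB\widehat Z^*$ are then $B$-centered, so these two algebras are free over $D$. Conjugation by $\widehat Y$ shows that $YZ$ has the second property, and $YZ$ is distributed as $Y$. QED.

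\medskip
\textbf{Proof of Theorem \ref{tuples}:} Regard tuples as diagonal matrices, and let $D$ be the diagonal subalgebra of $B$. Then $G$ is the diagonal torus, and its free Haar elements are the tuples of free Haar unitaries. The map $\Phi_{\widehat X_k}$ multiplies $e_{ij}$ by $\tau(X_{k,i}X_{k,j}^*)$. Hence the product in (i) is the corresponding moment of $\Pi_{m,n}$, and
\[
\rho(\widehat\Pi_{m,n})=\max_{i<j}\prod_{k=m}^n|\tau(X_{k,i}X_{k,j}^*)|.
\]
So (ii) implies (i), and it is clear that (iii) implies (ii).

Assume (i), and fix $m$ and a small $\eta>0$. For all large $n$, the interval $[m,n]$ can be cut into four consecutive blocks whose products have $\rho(\cdot)\le\eta$. Proposition \ref{four} and Lemma \ref{entries} give $U_{m,n}$ at distance at most $C\eta^4$. Since $\eta$ is arbitrary, this proves (iii).

For identically distributed tuples, use blocks of length at least $\lfloor n/4\rfloor$, and note that $4\lfloor n/4\rfloor\ge n-3$. For the lower bound, one of the moments considered above has absolute value $\rho^n$ for $\Pi_{1,n}$ and vanishes for $U_{1,n}$. QED.

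\medskip
\textbf{Proof of Theorem \ref{matrices}:} The map $\Phi(b)=E_B(\widehat X_kb\widehat X_k^*)$ does not depend on $k$, and $\Phi^n(b)=E_B(\widehat\Pi_nb\widehat\Pi_n^*)$. Put
\[
D=\{b\in B:\|\Phi^nb\|_2=\|b\|_2\text{ for all }n\}
=\{b\in B:\widehat\Pi_nb\widehat\Pi_n^*\in B\text{ for all }n\}.
\]
The second description shows that $D$ is a subalgebra containing $e_{00}$. The first shows that $\Phi$ maps $D$ isometrically into itself, hence onto itself, and that $\Phi(b)=\widehat X_kb\widehat X_k^*$ on $D$. As $\Phi$ is a Hilbert space contraction, it also preserves $B^\circ$. Its spectral radius on $B^\circ$ is less than $1$, because an eigenvector with an eigenvalue of modulus one lies in $D$. So $\rho(\widehat\Pi_n)$ decays exponentially.

The automorphism $\Phi|_D$ preserves the matrix trace, and is therefore implemented by a unitary of $B$. This unitary commutes with $e_{00}$. After multiplication by a scalar it has the form $\widehat V$, and then $V$ normalizes $G$. The unitary $\widehat\Pi_n\widehat V^{-n}$ commutes with $D$ and conjugates $B$ onto $\widehat\Pi_nB\widehat\Pi_n^*$. Apply Proposition \ref{four} to four blocks of length at least $\lfloor n/4\rfloor$, and then Lemma \ref{entries} to $\Pi_nV^{-n}$. QED.

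\medskip
\textbf{Proof of Corollary \ref{liberation}:} Write $u_t=v^*u$, where $u$ and $v$ are distributed as $u_{t/2}$, and $u$, $v$, $Q_1\vee Q_2$ are free. By Lemma \ref{adjoin}, $(uQ_1u^*,Q_1,vQ_2v^*)$ is a free Markov triple. Its outer pair is conjugate to $(u_tQ_1u_t^*,Q_2)$. If $a\in Q_1\vee Q_2$ has trace zero, then freeness gives
\[
E_{Q_1\vee Q_2}(uau^*)=E_{Q_1\vee Q_2}(vav^*)=e^{-t/2}a.
\]
So $\dft(u_tQ_1u_t^*,Q_2)\le Ce^{-t}$ by Lemma \ref{words}(i). This holds for every time and every pair of algebras. Use it at time $t/2$ for the pairs $(Q_1,Q_1)$ and $(Q_2,Q_1)$. It shows that Theorem \ref{markov} applies to our triple with $\eps=Ce^{-t/2}$. QED.

\medskip
\textbf{Remark:} In Theorem \ref{tuples}, convergence for $m=1$ alone does not give the isomorphism. Let $h$ be a Haar unitary and $g=\operatorname{sign}(h+h^*)$. Take $X_1=(hg,g)$, and $X_k=(v_k,v_k)$ with $\tau(v_k)=1/2$ for $k\ge2$. Put $v=v_2\cdots v_n$. Then $\Pi_{1,n}=(hgv,gv)$ converges to a pair of free Haar unitaries. The operators $h^lvh^{-l}$ are free, so their averages converge in norm to $\tau(v)\ne0$ \citep{voi86}. Hence $C^*(\Pi_{1,n})$ contains $g$, and with it a nontrivial projection, for every $n$.

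\medskip
\textbf{Remark:} In Theorem \ref{markov}, the moments of order four cannot be omitted. Let $a_1,a_2$ be free symmetries of trace $\eta>0$, and let $s$ be a tensor-independent symmetry of trace zero. The symmetries $sa_1,s,sa_2$ generate a free Markov triple in which the moments of order two are at most $\eta$. But $sa_1$ and $sa_2$ both equal $1$ on a nonzero projection. So the von Neumann algebra that they generate has a minimal projection, and the free product has none.

\section{Proof of Proposition \ref{key}}\label{keyproof}

In this section $\{i,j\}=\{1,2\}$, and sums over $f$ and $T$ run over $\cF_j$ and $\cT$. We write $\cP=\cP_{12}$ and $|P|=|P|_{12}$. Wherever an operator is expected, a series $P$ stands for $P(x)$. Expansion in the chosen basis gives a linear map $\iota_j:B_j\to\cP$ with $(\iota_jb)(x)=b$ and $|\iota_jb|\le C\|b\|$.

Let $\delta_i$ be the derivation with $\delta_iz_a=z_a\otimes1-1\otimes z_a$ for letters of type $i$, and $\delta_iz_a=0$ for the other letters. We write $\delta_iP=\sum P'\otimes P''$. For a word $w$, this is a combination of the splittings $w=w'w''$ with coefficients $0$ and $\pm1$. Also,
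\begin{equation}\label{inner}
(\delta_1+\delta_2)P=P\otimes1-1\otimes P.
\end{equation}
For $a,b\in M$, define bounded linear functionals on $\cP$ by
\[
\lambda_a(P)=\tau(aP),\qquad\langle a,b\rangle_i(P)=\sum\tau\big(aP'E_D(P''b)\big).
\]
By \eqref{inner}, $\langle1,1\rangle_2=-\langle1,1\rangle_1$. The first lemma is the liberation identity for algebras that are free over $B$, rewritten in terms of $E_D$.

\begin{lemma}\label{freeness}
If $a,b\in A_j$, then $\langle a,b\rangle_i=-\sum_T\langle T^*a,bT\rangle_i$.
\end{lemma}

\textbf{Proof:} In $L^2(A_1\vee A_2)$, let $e_B$ be the projection onto $B$. Let $e_i$ be the projection onto the closed span of the alternating $B$-centered words whose last letter lies in $A_i$. The range of $e_i$ is invariant under left multiplication by $A_j$, and the range of $e_i+e_B$ is invariant under $A_i$. Thus $[e_i,y]=0$ for $y\in A_j$, and $[e_i,y]=ye_B-e_By$ for $y\in A_i$. It follows that $[e_i,aPb]=\sum aP'e_BP''b$. Since $e_i1=0$, evaluation in the vector state of $1$ gives
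\[
\sum\tau\big(aP'E_B(P''b)\big)=0.
\]
Substitute $E_By=E_Dy+\sum_TE_D(yT)T^*$. QED.

\medskip
For $S\in B^\circ$, put
\[
\gamma_{f,T}(S)=T^*f^*S\quad\text{if }f\ne1,\qquad\gamma_{1,T}(S)=(T^*S)^\circ .
\]
These elements lie in $A_j$, and Lemma \ref{defect} gives
\begin{equation}\label{gamma}
\|E_{B_j}\gamma_{f,T}(S)\|\le C\eps\|S\|,\qquad\|E_{B_j}S\|\le C\eps\|S\|.
\end{equation}

\begin{lemma}\label{system}
For $v\in A_j$ and $S\in B^\circ$,
\begin{align}
\langle1,1\rangle_1&=-\sum_T\langle T^*,T\rangle_1,\label{eq1}\\
\lambda_S&=\sum_{j=1}^2\Big(\lambda_{E_{B_j}S}-\sum_{f,T}\langle\gamma_{f,T}(S),fT\rangle_i\Big),\label{eq2}\\
\lambda_v&=\lambda_{E_{B_j}v}-\sum_{f,T}\langle T^*f^*v,fT\rangle_i.\label{eq3}
\end{align}
\end{lemma}

\textbf{Proof:} Equation \eqref{eq1} is a case of Lemma \ref{freeness}. The map $y\otimes y'\mapsto yE_{B_j}(y')$ annihilates $\delta_jP$. By \eqref{inner}, it therefore sends $\delta_iP$ to $P-E_{B_j}P$. Since $E_{B_j}y=\sum_fE_D(yf)f^*$, we obtain
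\[
\lambda_v-\lambda_{E_{B_j}v}=\sum_f\langle f^*v,f\rangle_i .
\]
Lemma \ref{freeness} turns this into \eqref{eq3}.

Now take $v=S$, which belongs to both $A_1$ and $A_2$. For $\zeta\in D$ we have $\langle\zeta,b\rangle_i=\langle1,b\zeta\rangle_i$, and $\sum_TTE_D(T^*S)=S$. So the terms with $f=1$ in \eqref{eq3} add up to
\[
\sum_T\langle T^*S,T\rangle_i=\langle1,S\rangle_i+\sum_T\langle\gamma_{1,T}(S),T\rangle_i .
\]
By \eqref{inner}, $\langle1,S\rangle_1+\langle1,S\rangle_2=-\lambda_S$. If we add the equations \eqref{eq3} for $j=1$ and $j=2$, we get $2\lambda_S$ on the left, and $\lambda_S$ plus the right-hand side of \eqref{eq2} on the right. QED.

\medskip
This last cancellation is the essential one. By \eqref{gamma}, it leaves only brackets in which both arguments have small projections onto $B_j$.

Next we represent the brackets by series. For $p\in\cP$ with $\delta_ip=\sum p'\otimes p''$, put
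\[
L_ip=\sum\iota_2(E_Dp')\,p'',\qquad R_ip=\sum p'\,\iota_2(E_Dp'').
\]
For a word $w$ of length $l$ we have $|L_iw|,|R_iw|\le C\sum_{k=0}^l12^{l-k}\le C12^l$. So $L_i$ and $R_i$ are operators on $\cP$ of norm at most $C$. For $\xi,p,q\in\cP$, define
\[
\beta_i(\xi;p,q)=(-1)^{i-1}q\xi p-q(L_ip)-(R_iq)p .
\]
If $|\xi|\le1$, then $|\beta_i(\xi;p,q)|\le C|p||q|$. The Leibniz rule and the trace property give
\[
\langle1,1\rangle_i(pPq)=\tau(q(L_ip)P)+\langle p,q\rangle_i(P)+\tau((R_iq)pP).
\]
With $\sigma=\langle1,1\rangle_1-\lambda_\xi$, this becomes
\begin{equation}\label{leibniz}
\langle p,q\rangle_i(P)=\lambda_{\beta_i(\xi;p,q)}(P)+(-1)^{i-1}\sigma(pPq).
\end{equation}

\begin{lemma}\label{solve}
If $\eps$ is small, there are $\xi\in\cP$ and linear maps $\theta:B^\circ\to\cP$ and $\Theta_j:A_j\to\cP$, with $|\xi|\le1$ and $\|\theta\|,\|\Theta_j\|\le C\eps$, such that
\begin{align}
\xi&=-\sum_T\beta_1\big(\xi;\theta(T^*),\theta(T)\big),\label{fp1}\\
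\theta(S)&=\sum_{j=1}^2\Big(\iota_jE_{B_j}S-\sum_{f,T}\beta_i\big(\xi;\Psi_j(\gamma_{f,T}(S)),\iota_j(f)\theta(T)\big)\Big),\label{fp2}\\
\Theta_j(v)&=-\sum_{f,T}\beta_i\big(\xi;\Psi_j(T^*f^*v),\iota_j(f)\theta(T)\big),\label{fp3}
\end{align}
where $\Psi_j=\iota_jE_{B_j}+\Theta_j$. The solution is norm-continuous along the paths described in Proposition \ref{key}.
\end{lemma}

\textbf{Proof:} Write $\|\Theta\|=\max_j\|\Theta_j\|$. Let $K\ge1$ satisfy $K^2\eps\le1$, and consider the closed set
\[
\Omega=\{(\xi,\theta,\Theta):|\xi|\le1,\ \|\theta\|\le K\eps,\ \|\Theta\|\le K^2\eps\}.
\]
Denote the right-hand sides of the three equations by $\tilde\xi,\tilde\theta,\tilde\Theta$. In the following estimates $C$ does not depend on $K$. On $\Omega$ we have $\|\Psi_j\|\le C$ and, by \eqref{gamma}, $|\Psi_j(\gamma_{f,T}(S))|\le CK^2\eps\|S\|$. Therefore
\[
|\tilde\xi|\le CK^2\eps^2,\qquad\|\tilde\theta\|\le C\eps+CK^3\eps^2,\qquad\|\tilde\Theta\|\le CK\eps .
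\]
Let $\Delta$ denote the difference between the values at two points of $\Omega$. Since $\beta_i$ is affine in $\xi$ and bilinear in $(p,q)$,
\begin{align*}
|\Delta\tilde\xi|+\|\Delta\tilde\theta\|&\le CK^3\eps\,(|\Delta\xi|+\|\Delta\theta\|+\|\Delta\Theta\|),\\
\|\Delta\tilde\Theta\|&\le C\|\Delta\theta\|+CK\eps\,(|\Delta\xi|+\|\Delta\Theta\|).
\end{align*}
Fix one $C\ge1$ for all these estimates, and take $K=4C$. For small $\eps$, the map sends $\Omega$ into itself and has Lipschitz constant at most $1/2$ in the norm $|\xi|+\|\theta\|+\|\Theta\|/K$. So it has a unique fixed point in $\Omega$.

Along a path, the elements $f$ and the maps $\iota_jE_{B_j}$ are norm-continuous. So are $L_i$ and $R_i$: changing $x$ by $\eta$ changes the value of a word of length $k$ by at most $k\eta$, and $\sum k12^{-k}<\infty$. The set $\Omega$ and the contraction constant stay the same, so the fixed point is continuous. QED.

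\medskip
It remains to identify this solution. For a functional $\varphi$ on $\cP$, put
\[
\|\varphi\|_{(r)}=\sup_w|\varphi(w)|\,r^{-|w|}.
\]
Thus $\|\cdot\|_{(12)}$ is the dual norm, and $\|\lambda_a\|_{(r)}\le\|a\|$ for $r\ge1$.

\begin{lemma}\label{dual}
For $a,b\in M$,
\[
\|\langle a,b\rangle_i\|_{(12)}\le C\min\{\|\lambda_a\|_{(12)}\|\lambda_b\|_{(6)},\ \|\lambda_a\|_{(6)}\|\lambda_b\|_{(12)}\}.
\]
Moreover, $\|\lambda_{fT}\|_{(6)}\le C\eps$ for $f\in\cF_j$ and $T\in\cT$.
\end{lemma}

\textbf{Proof:} Let $\zeta$ run over a self-adjoint orthonormal basis of $D$. Then
\[
\tau\big(aw'E_D(w''b)\big)=\sum_\zeta\lambda_a\big(w'\iota_2(\zeta)\big)\,\lambda_b\big(\iota_2(\zeta)w''\big).
\]
Sum over the splittings of a word of length $l$, and use $\sum_{k=0}^l6^k12^{l-k}\le2\cdot12^l$. This gives the first claim. The second follows from $\lambda_{fT}(w)=\tau(Twf)$ and Lemma \ref{words}(ii), in which $\eta\le C\eps$ by Lemma \ref{defect}. QED.

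\begin{lemma}\label{identify}
If $\eps$ is small, the solution in Lemma \ref{solve} satisfies $\lambda_v=\lambda_{\Psi_j(v)}$ for all $v\in A_j$.
\end{lemma}

\textbf{Proof:} Consider the three finite numbers
\begin{align*}
\alpha_1&=\|\sigma\|_{(12)},\\
\alpha_2&=\sup\{\|\lambda_{S-\theta(S)}\|_{(12)}:S\in B^\circ,\ \|S\|\le1\},\\
\alpha_3&=\sup\{\|\lambda_{v-\Psi_j(v)}\|_{(12)}:j=1,2,\ v\in A_j,\ \|v\|\le1\}.
\end{align*}
Let $b=fT$ and $q=\iota_j(f)\theta(T)$, or let $b=T$ and $q=\theta(T)$. In both cases
\[
|q|\le C\eps,\qquad\|\lambda_b\|_{(6)}\le C\eps,\qquad\|\lambda_{b-q}\|_{(12)}\le C\alpha_2 .
\]
In the first case the last bound holds because $\lambda_{b-q}(P)=\lambda_{T-\theta(T)}(P\iota_j(f))$. For $a\in M$ and $p\in\cP$, write
\[
\langle a,b\rangle_i=\langle a-p,b\rangle_i+\langle p,b-q\rangle_i+\langle p,q\rangle_i .
\]
Apply Lemma \ref{dual} to the first two terms, and \eqref{leibniz} to the third. We get
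\begin{equation}\label{error}
\|\langle a,b\rangle_i-\lambda_{\beta_i(\xi;p,q)}\|_{(12)}\le C\eps\|\lambda_{a-p}\|_{(12)}+C|p|(\alpha_2+\eps\alpha_1).
\end{equation}

Now apply $\lambda$ to \eqref{fp1}--\eqref{fp3}, subtract the results from \eqref{eq1}--\eqref{eq3}, and estimate each term by \eqref{error}. In the first equation, $a=T^*$ and $p=\theta(a)$, so $|p|\le C\eps$. In the second, $a=\gamma_{f,T}(S)$ and $p=\Psi_j(a)$, so $|p|\le C\eps$ by \eqref{gamma}. In the third, $a=T^*f^*v$ and $p=\Psi_j(a)$, so $|p|\le C$. Hence
\[
\alpha_1+\alpha_2\le C\eps(\alpha_1+\alpha_2+\alpha_3),\qquad\alpha_3\le C\alpha_2+C\eps(\alpha_1+\alpha_3).
\]
Substitution of the first inequality in the second gives $\alpha_1+\alpha_2+\alpha_3\le C\eps(\alpha_1+\alpha_2+\alpha_3)$. For small $\eps$, all three numbers vanish. QED.

\medskip
Lemma \ref{identify} is the orthogonality statement of Proposition \ref{key}. The bound \eqref{keybound} follows from \eqref{fp3} and $\|\theta\|,\|\Theta_j\|\le C\eps$. Continuity was shown in Lemma \ref{solve}. Proposition \ref{key} is proved.

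\section{Conclusion}\label{conclusion}

\citet{kargin} calls the convergence of a product \emph{essential} if it survives the removal of finitely many factors. For free tuples of unitary operators, essential convergence to free Haar unitaries is decided by the first and second moments. Whenever it holds, every sufficiently long product already generates $C_r^*(\mathbb F_d)$ and is close in norm to free Haar generators of this algebra. For identically distributed unitary matrices, the analogous statement needs no assumption at all, and the limits are free Haar elements of block groups, up to a deterministic translation. Both facts, and liberation in finite time, have one cause: if the outer algebras of a finite-dimensional free Markov triple are almost free from the middle one up to order four, then they generate an exact free product.

\begin{thebibliography}{99}

\bibitem[Anshelevich et al.(2014)]{awz} M. Anshelevich, J.-C. Wang, and P. Zhong. Local limit theorems for multiplicative free convolutions. \emph{J. Funct. Anal.} 267, 2014.

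\bibitem[Bercovici and Voiculescu(1995)]{bv} H. Bercovici and D. Voiculescu. Superconvergence to the central limit and failure of the Cram\'er theorem for free random variables. \emph{Probab. Theory Related Fields} 103, 1995.

\bibitem[Biane(1997)]{biane} P. Biane. Free Brownian motion, free stochastic calculus and random matrices. In \emph{Free Probability Theory}, Fields Inst. Commun. 12, 1997.

\bibitem[C\'ebron and Ulrich(2016)]{cu} G. C\'ebron and M. Ulrich. Haar states and L\'evy processes on the unitary dual group. \emph{J. Funct. Anal.} 270, 2016.

\bibitem[Collins and Kemp(2014)]{ck} B. Collins and T. Kemp. Liberation of projections. \emph{J. Funct. Anal.} 266, 2014.

\bibitem[Dabrowski et al.(2021)]{dgs} Y. Dabrowski, A. Guionnet, and D. Shlyakhtenko. Free transport for convex potentials. \emph{New Zealand J. Math.} 52, 2021.

\bibitem[Dykema(1993)]{dyk} K. Dykema. On certain free product factors via an extended matrix model. \emph{J. Funct. Anal.} 112, 1993.

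\bibitem[Elliott et al.(2026)]{eln} G. A. Elliott, C. G. Li, and Z. Niu. Classification of reduced free products of nuclear $C^*$-algebras. arXiv:2610.36459, 2026.

\bibitem[Guionnet and Shlyakhtenko(2014)]{gs} A. Guionnet and D. Shlyakhtenko. Free monotone transport. \emph{Invent. Math.} 197, 2014.

\bibitem[Izumi and Ueda(2015)]{iu} M. Izumi and Y. Ueda. Remarks on free mutual information and orbital free entropy. \emph{Nagoya Math. J.} 220, 2015.

\bibitem[Jekel(2019)]{jekel} D. Jekel. Conditional expectation, entropy, and transport for convex Gibbs laws in free probability. arXiv:1906.10051, 2019.

\bibitem[Ji et al.(2020)]{mip} Z. Ji, A. Natarajan, T. Vidick, J. Wright, and H. Yuen. $\mathrm{MIP}^*=\mathrm{RE}$. arXiv:2001.04383, 2020.

\bibitem[Kargin(2008)]{kargin} V. Kargin. A limit theorem for products of free unitary operators. arXiv:0805.0374, 2008.

\bibitem[Kawada and It\^o(1940)]{ki} Y. Kawada and K. It\^o. On the probability distribution on a compact group. I. \emph{Proc. Phys.-Math. Soc. Japan} 22, 1940.

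\bibitem[McClanahan(1992)]{mcc} K. McClanahan. $C^*$-algebras generated by elements of a unitary matrix. \emph{J. Funct. Anal.} 107, 1992.

\bibitem[Moser(1965)]{moser} J. Moser. On the volume elements on a manifold. \emph{Trans. Amer. Math. Soc.} 120, 1965.

\bibitem[Pimsner and Popa(1986)]{pp} M. Pimsner and S. Popa. Entropy and index for subfactors. \emph{Ann. Sci. \'Ecole Norm. Sup.} 19, 1986.

\bibitem[Pimsner and Voiculescu(1982)]{pv} M. Pimsner and D. Voiculescu. $K$-groups of reduced crossed products by free groups. \emph{J. Operator Theory} 8, 1982.

\bibitem[Shlyakhtenko(2026)]{shl} D. Shlyakhtenko. On the isomorphism of semicircular algebras: free complementation in free group factors. arXiv:2610.19590, 2026.

\bibitem[Voiculescu(1986)]{voi86} D. Voiculescu. Addition of certain non-commuting random variables. \emph{J. Funct. Anal.} 66, 1986.

\bibitem[Voiculescu(1999)]{voi99} D. Voiculescu. The analogues of entropy and of Fisher's information measure in free probability theory. VI. Liberation and mutual free information. \emph{Adv. Math.} 146, 1999.

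\bibitem[Voiculescu et al.(1992)]{vdn} D. Voiculescu, K. Dykema, and A. Nica. \emph{Free Random Variables}. CRM Monograph Series 1, Amer. Math. Soc., 1992.

\end{thebibliography}

\end{document}
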